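\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bF}{\mathbf F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\lm}{\lambda_{\max}}

\title{Dirac points throughout the spectrum of a honeycomb lattice of impenetrable obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

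\begin{abstract}
We determine all Dirac points at the vertices of the Brillouin zone for a honeycomb lattice of circular Dirichlet or Neumann obstacles. For all but countably many radii, up to the radius at which the obstacles touch, every eigenvalue at a vertex is either simple or a Dirac point with nonzero slope. Thus a single crystal has infinitely many Dirac points. They obey a Weyl law and involve two thirds of all bands. The proof combines the logarithmic term in the small-obstacle expansion, the nonvanishing of Hecke sums over the Eisenstein integers, and analytic continuation in the radius. The same classification holds for generic obstacle shapes with sixfold symmetry and for generic honeycomb Schr\"odinger operators. We also prove that Dirac points occur away from the vertices, and that their Bloch vectors become dense in the Brillouin zone as the radius tends to zero.
\end{abstract}

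\section{Introduction}

Many designs of topological photonic and phononic materials start from a Dirac point, where two dispersion surfaces of a periodic medium meet in a cone. A perturbation that breaks a symmetry separates the two surfaces, and waves guided along an interface appear at nearby frequencies \cite{HR,FLW16,LWZ,LLQZ}. The Dirac points of a crystal therefore determine the frequencies at which such a device can work. Computed band diagrams show many of them, in high bands as well as low ones. This raises two basic questions: how many Dirac points does a given crystal have, and where are they?

Dirac points were first found in the tight-binding model of graphene by Wallace \cite{Wallace}, and later in quantum graphs by Kuchment and Post \cite{KP}. Grushin \cite{Grushin} treated weak honeycomb potentials. Fefferman and Weinstein \cite{FW} continued the lowest Dirac point of a weak potential to all coupling constants outside a countable set, and Berkolaiko and Comech \cite{BC} explained the role of the symmetries. Further results cover strong potentials, divergence-form operators, bubbles and high-contrast media \cite{FLW18,LWZ,AFHLY,CW}. Recently Huang, Li and Liu \cite{HLL} continued one Dirac point of a high-contrast dielectric to all inclusion sizes outside a discrete set. For point scatterers, Lee \cite{Lee} found infinitely many conical singularities pinned at the free eigenvalues, in general of high multiplicity.

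For small circular obstacles, Li, Lin and Zhang \cite{LLZ} obtained Dirac points near the first three free eigenvalues in the Dirichlet case and near the first one in the Neumann case. They indicated that the higher free eigenvalues could be treated in the same way, for obstacles that are sufficiently small. They also observed Dirac points away from the vertices numerically and left their analysis open. To our knowledge, no crystal with obstacles of positive size, and no honeycomb Schr\"odinger operator with a bounded potential, was known to have infinitely many Dirac points.

In this paper we study the structure of \cite{LLZ} in all bands and for all obstacle sizes. Identify $\bbR^2$ with $\bbC$, write $p\cdot x$ for the Euclidean product, and let $\tau=e^{2\pi i/3}$. The lattice and the reciprocal lattice are
\[
\Lambda=a\,\bbZ[\tau],\qquad \Lambda^*=2M\,\bbZ[\tau],\qquad M=\frac{2\pi i}{\sqrt3\,a}.
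\]
The Brillouin zone is a hexagon with center $\Gamma=0$, edge midpoint $M$ and vertex $K=4\pi/(3a)$. Let $Y$ be the hexagonal cell of $\Lambda$ centered at $0$, let $D_\eps=\{|x|<\eps\}$ with $0<\eps<a/2$, and let $Y_\eps=Y\setminus\overline{D_\eps}$. For a Bloch vector $\kappa$ we consider the eigenvalue problem
\begin{equation}\label{eq:evp}
\Delta u+\lambda u=0\ \text{ in }\bbR^2\setminus(\overline{D_\eps}+\Lambda),\qquad u(x+e)=e^{i\kappa\cdot e}u(x)\ \text{ for }e\in\Lambda,
\end{equation}
where $\lambda=\omega^2$. On $\partial D_\eps$ we impose the Dirichlet condition $u=0$ or the Neumann condition $\partial_ru=0$. The two problems are treated together, with $\sigma=1$ in the Dirichlet case and $\sigma=-1$ in the Neumann case.

We call $(\kappa^*,\lambda^*)$ a \emph{Dirac point} if $\lambda^*$ has multiplicity exactly two at $\kappa^*$ and the two bands through it satisfy
\begin{equation}\label{eq:cone}
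\lambda_\pm(\kappa^*+\delta)=\lambda^*+b\cdot\delta\pm|A\delta|+O(|\delta|^2)
\end{equation}
with a vector $b$ and an invertible matrix $A$. It is \emph{isotropic} if $b=0$ and $A$ is a multiple of the identity. In that case $\omega_\pm=\omega^*\pm v_D|\delta|+O(|\delta|^2)$, and $v_D>0$ is the \emph{slope}.

Our main result is Theorem \ref{thm:main}. It states that \emph{for all but countably many $\eps\in(0,a/2)$, every eigenvalue at $K$ is either simple or an isotropic Dirac point, and the number of Dirac points at $K$ with frequency at most $\omega$ is}
\[
\frac{|Y_\eps|}{12\pi}\,\omega^2+o(\omega^2).
\]
By symmetry the same holds at all six vertices. Exceptional radii do occur, at least for the Dirichlet problem (Proposition \ref{prop:exc}). The classification extends to generic obstacle shapes, and it gives a version of the Fefferman--Weinstein theorem for all bands of a generic potential (Theorems \ref{thm:shape} and \ref{thm:pot}). We also answer the question of \cite{LLZ} on other Bloch vectors: every open subset of the Brillouin zone, or of the segment $\Gamma M$, carries a Dirac point once $\eps$ is small (Corollary \ref{cor:dense}). This last result concerns small obstacles only.

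There are two obstacles to treating all bands. First, the free eigenvalues at $K$ have unbounded multiplicity, and the leading term of the slope is an algebraic expression in lattice points with no evident reason to be nonzero. We bypass it by showing that the terms containing $\ln\eps$ cannot all vanish. This reduces to the nonvanishing of a Hecke sum. Second, an analytic eigenvalue branch could escape to infinity as $\eps\to0$, and would then be invisible to any asymptotic expansion. We exclude this with an estimate that is uniform in the frequency.

Several ingredients have precedents. Continuation in a parameter is used as in \cite{FW,HLL}. The need to control the limits of analytic branches was emphasized by Hillairet and Judge \cite{HJ}. The splitting of a multiple eigenvalue by a small hole according to orders of vanishing is due to Abatangelo, L\'ena and Musolino \cite{ALM}. Treating $\eps$ and a logarithmic quantity as independent variables is a device of the functional analytic approach to small holes \cite{DLM}. Formal band asymptotics for small Dirichlet scatterers are given in \cite{SC}.

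The paper proceeds as follows. Section 2 gives a criterion for conical singularities and replaces the obstacle by an interaction on a fixed circle. Section 3 finds all eigenvalues at $K$ for small obstacles, and Section 4 shows that the double ones are conical. Section 5 proves the main theorem. Section 6 treats other Bloch vectors, and Section 7 treats other honeycomb structures.

\section{Symmetry and reduction of the eigenvalue problem}

Inner products of functions are normalized by the factor $|Y|^{-1}$, so that Bloch plane waves are orthonormal on $Y$. All inner products are antilinear in the first argument.

\subsection{A criterion for the conical singularity}

For eigenfunctions $u,v$ with the same $\kappa$ and $\lambda$, define the flux
\[
\bF(v,u)=(F_1,F_2)(v,u)=\frac{-i}{|Y|}\int_{Y_\eps}(\bar v\nabla u-u\nabla\bar v)\,dx .
\]

\begin{lemma}\label{lem:cone}
Let $\lambda^*$ be a double eigenvalue at $\kappa^*$, with orthonormal eigenfunctions $u_1,u_2$. Then $(\kappa^*,\lambda^*)$ is a Dirac point if and only if, for every $\delta\in\bbR^2\setminus\{0\}$, the matrix $[\delta\cdot\bF(u_i,u_j)]$ is not a multiple of the identity.
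\end{lemma}

\begin{proof}
The problem at $\kappa^*+\delta$ is unitarily equivalent to that of the form $\|(\nabla+i\delta)u\|^2$ on the form domain at $\kappa^*$. The term linear in $\delta$ is $\delta\cdot\bF(u,u)$. By degenerate perturbation theory, $\lambda_\pm-\lambda^*$ are the eigenvalues of $[\delta\cdot\bF(u_i,u_j)]$ up to $O(|\delta|^2)$. These eigenvalues equal half the trace plus or minus the norm of the traceless part. The square of that norm is a nonnegative quadratic form in $\delta$, and the claim follows.
\end{proof}

The flux can be computed away from the obstacle. Let $\eps<R<a/2$, and choose smooth periodic functions $X_1,X_2$ with $X_k=x_k$ on $D_R$. The field $\bar v\nabla u-u\nabla\bar v$ is periodic and divergence free, and its normal component vanishes on $\partial D_\eps$. Hence
\begin{equation}\label{eq:local}
F_k(v,u)=\frac{-i}{|Y|}\int_{Y\setminus D_R}\nabla(x_k-X_k)\cdot(\bar v\nabla u-u\nabla\bar v)\,dx .
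\end{equation}
The right side is a bounded sesquilinear form on $H^1(Y)$ that does not depend on $\eps$. We use it to define $\bF$ on all quasi-periodic $H^1$ functions. The same argument without an obstacle gives, for $p,q\in\kappa+\Lambda^*$ with $|p|=|q|$,
\begin{equation}\label{eq:freeflux}
\bF(e^{ip\cdot x},e^{iq\cdot x})=2p\,\delta_{pq}.
\end{equation}

\subsection{Symmetry classes at the vertex}

The problem at $\kappa=K$ is invariant under $x\mapsto\tau x$ and $x\mapsto\bar x$. We say that $u$ is of \emph{class} $j\in\{0,1,-1\}$ if $u(\tau x)=\tau^ju(x)$. Class $0$ splits into the classes $\mathsf e$ and $\mathsf o$ of functions that are even and odd under $x\mapsto\bar x$. The antiunitary map
\[
(\cP u)(x)=\overline{u(-x)}
\]
preserves \eqref{eq:evp} for every $\kappa$. At $K$ it exchanges the classes $1$ and $-1$, so these have the same eigenvalues. Set $F_\pm=F_1\pm iF_2$ and
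\[
Q(u)=F_+(\cP u,u).
\]
Since $\cP$ is antilinear, $Q$ is a complex quadratic form. In particular it is holomorphic in $u$.

\begin{lemma}\label{lem:K}
An eigenvalue at $K$ is a Dirac point if and only if it is a simple eigenvalue of class $1$, it is not an eigenvalue of class $0$, and its eigenfunction $u$ of class $1$ satisfies $Q(u)\ne0$. The Dirac point is then isotropic, with slope $v_D=|Q(u)|/(4\omega\|u\|^2)$.
\end{lemma}

\begin{proof}
Let $u,v$ be eigenfunctions of classes $j,j'$. Rotating the variable of integration gives $F_\pm(v,u)=\tau^{j-j'\pm1}F_\pm(v,u)$. So $\bF$ vanishes on pairs from the same class, and a double eigenvalue of class $0$ is not a Dirac point. Any other double eigenvalue has an orthonormal basis $u,\cP u$ with $u$ of class $1$. Here $F_-(\cP u,u)=0$ and $\delta\cdot\bF=\frac12(\bar\delta F_++\delta F_-)$. The matrix of Lemma \ref{lem:cone} thus has zero diagonal and off-diagonal entries of modulus $\frac12|Q(u)||\delta|$.
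\end{proof}

\begin{definition}
The spectrum at $K$ is \emph{regular} if the eigenvalues of classes $0$ and $1$, listed together with multiplicity, are pairwise distinct, and $Q\neq0$ on every eigenfunction of class $1$. It is \emph{regular below $\lm$} if this holds for the eigenvalues $\lambda\le\lm$.
\end{definition}

By Lemma \ref{lem:K}, the spectrum is regular exactly when every eigenvalue is simple or a Dirac point.

\subsection{The obstacle as an interaction on a fixed circle}

Fix $\lm>0$ and $R\in(0,a/2)$ with $\lm R^2<1/2$. Throughout, $|\lambda|R^2<1/2$. For $n\ge0$ let
\[
j_n(z)=\sum_{i\ge0}\frac{n!\,(-z/4)^i}{i!\,(n+i)!},\qquad \phi_n(r)=r^nj_n(\lambda r^2),\qquad c_n=\frac{(\sqrt\lambda/2)^n}{n!}.
\]
The Bessel function is then $J_n(\sqrt\lambda\,r)=c_n\phi_n(r)$, and $|j_n(z)-1|<0.3$ for $|z|\le1$. The radial solution of order $n$ that satisfies the boundary condition at $r=\eps$ is
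\[
y_n(r)=\phi_n(r)\Big(A_n+\int_\eps^r\frac{ds}{s\,\phi_n(s)^2}\Big),\qquad
A_n=\begin{cases}0,&\sigma=1,\\ -1/(\eps\,\phi_n(\eps)\phi_n'(\eps)),&\sigma=-1.\end{cases}
\]
Put
\begin{equation}\label{eq:bn}
I_n=\frac{y_n(R)}{\phi_n(R)},\qquad b_n=\frac{\alpha}{\phi_n(R)^2I_n},\qquad \alpha=\frac{2\pi}{|Y|},\qquad L=\ln\frac R\eps .
\end{equation}
For $\sigma=-1$ and $\lambda=0$ we take $y_0=1$ and $b_0=0$, which is the limiting value.

\begin{lemma}\label{lem:In}
There are functions $r_n(\lambda,\eps)$, holomorphic for $|\lambda|R^2<1/2$, $|\eps|<R/2$ and bounded uniformly in $n$, such that
\begin{align}
2n\eps^{2n}I_n&=\sigma+\eps^2r_n+2n\,c_n^2\,\eps^{2n}L\qquad(n\ge1),\label{eq:In}\\
I_0&=L+r_0+\frac{1-\sigma}{\lambda\eps^2}.\label{eq:I0}
\end{align}
In particular $\sup_n|b_n|\to0$ as $\eps\to0$, uniformly in $\lambda$.
\end{lemma}

\begin{proof}
Write $j_n(z)^{-2}=\sum_ie_{n,i}z^i$. Then $e_{n,0}=1$, and $|e_{n,i}|\le3$ by Cauchy's estimate. The Wronskian identity gives $\int dt/(tJ_n(t)^2)=\pi Y_n(t)/(2J_n(t))$, which is $\ln t$ plus a meromorphic function. Hence $e_{n,n}\lambda^n=c_n^2$. Termwise integration gives, for $n\geq1$,
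\[
2n\eps^{2n}\int_\eps^R\frac{ds}{s\phi_n^2}=2nc_n^2\eps^{2n}L+\sum_{i\ne n}\frac{n\,e_{n,i}\lambda^i}{n-i}\Big(\eps^{2i}-R^{2i}\frac{\eps^{2n}}{R^{2n}}\Big).
\]
Since $|n/(n-i)|\le i+1$, the sum is holomorphic and equals $1+O(\eps^2)$ uniformly in $n$. This is \eqref{eq:In} for $\sigma=1$. For $\sigma=-1$ we add, with $z=\lambda\eps^2$,
\[
2n\eps^{2n}A_n=\frac{-2}{j_n(z)\big(j_n(z)+2zj_n'(z)/n\big)}=-2+O(\eps^2).
\]
For $n=0$ the integral is $L$ plus a holomorphic function, and the Neumann constant $A_0=-1/(2zj_0j_0')$ is $2/z$ plus a holomorphic function.
\end{proof}

Let $H^1_\kappa$ be the space of $\kappa$-quasi-periodic $H^1_{\rm loc}$ functions on the whole plane, and let $H_\kappa$ be $-\Delta$ as a map from $H^1_\kappa$ to its dual. Define the bounded operators $\gamma:H^1_\kappa\to\ell^2(\bbZ)$ and $B:\ell^2(\bbZ)\to\ell^2(\bbZ)$ by
\[
\gamma_\ell U=\frac{i^{-|\ell|}}{2\pi}\int_0^{2\pi}U(Re^{i\theta})e^{-i\ell\theta}d\theta,\qquad B=\diag(b_{|\ell|}).
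\]
With $\zeta_p=p/|p|$, the Jacobi--Anger expansion gives $\gamma_\ell e^{ip\cdot x}=J_{|\ell|}(|p|R)\,\zeta_p^{-\ell}$.

Given a solution $u$ of \eqref{eq:evp}, let $U\in H^1_\kappa$ equal $u$ outside $D_R+\Lambda$. Inside $D_R$, let $U$ be the smooth solution of $\Delta U+\lambda U=0$ with the same trace.

\begin{lemma}\label{lem:equiv}
For small $\eps$, the map $u\mapsto U$ is a bijection from the solutions of \eqref{eq:evp} with the boundary condition onto the solutions of
\begin{equation}\label{eq:pencil}
(H_\kappa-\lambda+\gamma^*B\gamma)U=0.
\end{equation}
It commutes with the symmetries and preserves $\bF$. If $\lambda$ is real and $U$ converges in $H^1(Y)$ as $\eps\to0$, then $u-U\to0$ in $L^2(Y)$, where $u$ is extended by zero.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:In}, none of the numbers $\phi_n(R)$, $y_n(R)$ vanishes. The boundary value problems in $D_R$ and in the annulus $\eps<r<R$, with data on $r=R$, are therefore uniquely solvable. Their Dirichlet-to-Neumann maps are diagonal in the Fourier basis, and they differ by
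\[
\frac{y_n'(R)}{y_n(R)}-\frac{\phi_n'(R)}{\phi_n(R)}=\frac1{R\,\phi_n(R)^2I_n},\qquad n=|\ell|.
\]
By Green's formula, \eqref{eq:pencil} says that $U$ solves the Helmholtz equation off the circle and that $\partial_rU$ has exactly this jump. This proves the bijection. The flux is preserved by \eqref{eq:local}.

In the annulus, the $\ell$th Fourier coefficient of $U-u$ is that of $U$ multiplied by $I_n^{-1}\int_r^Rds/(s\phi_n^2)$. By Lemma \ref{lem:In} and its proof, this factor is uniformly bounded and tends to zero for fixed $r$ and $n$. Dominated convergence gives the last claim.
\end{proof}

\subsection{Reduction to a finite matrix}

Fix $\kappa_0$ and $\rho>0$ with $\rho^2<\lm$ such that the \emph{shell}
\[
S=\{p\in\kappa_0+\Lambda^*:|p|=\rho\}
\]
is not empty. Such a $\rho$ is called a singular frequency in \cite{LLZ}. For $\kappa=\kappa_0+\delta$ and $f\in\bbC^S$, let $u_f=\sum_pf(p)e^{i(p+\delta)\cdot x}$. Let $P$ be the orthogonal projection onto these functions, which we identify with $\bbC^S$. The operators
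\[
\cG=(H_\kappa-\lambda)^{-1}(1-P),\qquad G=\gamma\,\cG\gamma^*
\]
are bounded and, after conjugation by $e^{i\delta\cdot x}$, holomorphic in $(\delta,\lambda)$ near $(0,\rho^2)$. With $u_f=PU$ and $s=B\gamma U$, equation \eqref{eq:pencil} becomes
\begin{equation}\label{eq:system}
U=u_f-\cG\gamma^*s,\qquad \diag(\lambda-|p+\delta|^2)f=P\gamma^*s,\qquad s=B(\gamma u_f-Gs).
\end{equation}
Eliminating $s$ gives $\cM f=0$, where
\begin{equation}\label{eq:M}
\cM=\diag(|p+\delta|^2-\lambda)+P\gamma^*(1+BG)^{-1}B\gamma P .
\end{equation}
For real $(\delta,\lambda)$ the matrix $\cM$ is Hermitian. It is also real, because $\cP$ acts on $f$ by complex conjugation.

The second term in \eqref{eq:M} tends to zero with $\eps$. By Cauchy's estimate, $\partial_\lambda\cM=-1+o(1)$. For small $\eps$ and $\delta$, each ordered eigenvalue of $\cM$ therefore vanishes exactly once for $\lambda$ near $\rho^2$. So \eqref{eq:evp} has exactly $|S|$ eigenvalues near $\rho^2$, counted with multiplicity. At $K$ the same count applies in each class. Away from the free eigenvalues, the operator in \eqref{eq:pencil} is invertible for small $\eps$, so there are no other eigenvalues below $\lm$.

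\section{Eigenvalues at the vertex for small obstacles}

In this section and the next, $\kappa=\kappa_0=K$ and a shell $S$ is fixed.

\subsection{Arithmetic of the shells}

Since $2M=\sqrt{-3}\,K$, we have
\[
S=\{Kz:\ z\in\bbZ[\tau],\ z\equiv1\bmod\sqrt{-3},\ |z|^2=n\},\qquad n=\rho^2/K^2.
\]
This set is invariant under multiplication by $\tau$ and under conjugation. The following lemma is a classical property of Hecke characters. We include its proof.

\begin{lemma}\label{lem:hecke}
For every integer $h$ we have $\sum_{p\in S}\zeta_p^{3h}\ne0$.
\end{lemma}

\begin{proof}
Let $h\ne0$. An ideal $\mathfrak a$ of $\bbZ[\tau]$ prime to $3$ has exactly three generators congruent to $1$ modulo $\sqrt{-3}$, namely $z,\tau z,\tau^2z$. Thus $\chi(\mathfrak a)=(z/|z|)^{3h}$ is well defined and completely multiplicative. The sum equals $3\sum_{N\mathfrak a=n}\chi(\mathfrak a)$, which factors over the prime powers $q^b$ in $n$.

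An inert prime has even $b$ and contributes $\pm1$. A split prime $q=\varpi\bar\varpi$ contributes
\[
\sum_{i=0}^bw^{2i-b}=\frac{w^{b+1}-w^{-b-1}}{w-w^{-1}},\qquad w=\chi((\varpi)).
\]
The primes $\varpi$ and $\bar\varpi$ are not associates, so $w^2=(\varpi/\bar\varpi)^{3h}$ is not a root of unity. Hence no factor vanishes.
\end{proof}

The functions on the circle in each class have the following orthonormal basis $\psi_0,\psi_1,\dots$ for the measure $d\theta/2\pi$. Their orders $n_0<n_1<\cdots$ are strictly increasing.
\[
\begin{array}{lll}
\text{class }1:& e^{i\theta},\ e^{-2i\theta},\ e^{4i\theta},\ e^{-5i\theta},\dots& n_i=1,2,4,5,\dots\\
\text{class }\mathsf e:& 1,\ \sqrt2\cos3\theta,\ \sqrt2\cos6\theta,\dots& n_i=0,3,6,\dots\\
\text{class }\mathsf o:& \sqrt2\sin3\theta,\ \sqrt2\sin6\theta,\dots& n_i=3,6,\dots
\end{array}
\]
We also regard $\psi_i$ as an element of $\bbC^S$, by evaluating it at $e^{i\theta}=\zeta_p$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ then refer to $\bbC^S$.

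Let $m$ be the dimension of a class in $\bbC^S$. Then $\psi_0,\dots,\psi_{m-1}$ is a basis of that class. For class $1$ we have $m=|S|/3$, and these functions are $\zeta$ times $m$ consecutive powers of $\zeta^3$, which takes $m$ distinct values on $S$. For classes $\mathsf e$ and $\mathsf o$ they are $1$ or $\sin3\theta$ times polynomials in $\cos3\theta$ of degrees $0,\dots,m-1$. Vandermonde's determinant gives the claim in all three cases.

For $k<m$, let $\psi_k^\perp\ne0$ be the component of $\psi_k$ orthogonal to $\psi_0,\dots,\psi_{k-1}$. By \eqref{eq:freeflux},
\begin{equation}\label{eq:Qf}
Q(f):=Q(u_f)=2\rho\sum_{p\in S}\zeta_pf(p)^2 .
\end{equation}

\begin{lemma}\label{lem:alg}
Let $A,A'$ be matrices acting on $\bbC^S$.
\begin{itemize}
\item[(i)] If $\psi=e^{i\ell\theta}$ with $\ell\equiv1\bmod3$, then the rational function $z\mapsto Q\big((z-A)^{-1}\psi\big)$ is not identically zero.
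\item[(ii)] If $\psi=\sqrt2\cos3h\theta$ and $\psi'=\sqrt2\sin3h\theta$, then the rational functions $\langle\psi,(z-A)^{-1}\psi\rangle$ and $\langle\psi',(z-A')^{-1}\psi'\rangle$ are different.
\end{itemize}
\end{lemma}

\begin{proof}
Let $z\to\infty$. In (i), $z^2Q((z-A)^{-1}\psi)$ tends to $2\rho\sum\zeta_p^{2\ell+1}$, and $3$ divides $2\ell+1$. In (ii), $z$ times the difference tends to $\|\psi\|^2-\|\psi'\|^2=2\sum\zeta_p^{6h}$. Both limits are nonzero by Lemma \ref{lem:hecke}.
\end{proof}

\subsection{Characteristic equations}

Fix one of the classes $1,\mathsf e,\mathsf o$. Use the basis $\psi_i$ in $\ell^2(\bbZ)$, and put $d_i=J_{n_i}(\rho R)>0$. The last two equations of \eqref{eq:system} read
\begin{equation}\label{eq:class}
(\lambda-\rho^2)f=\sum_id_is_i\psi_i,\qquad s_i=b_{n_i}\big(d_i\langle\psi_i,f\rangle-(Gs)_i\big).
\end{equation}
Fix $k<m$ with $N:=n_k\ge1$. We look for a solution of the form
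\[
\eta=\eps^{2N},\qquad \lambda=\rho^2+\alpha\eta\nu,\qquad s=\alpha\eta\hat s,\qquad \hat s_k=1/d_k .
\]
Then \eqref{eq:class} becomes
\begin{equation}\label{eq:scaled}
\begin{aligned}
\nu f&=\sum_id_i\hat s_i\psi_i,\\
\frac{\alpha\eta}{b_{n_i}}\,\hat s_i&=d_i\langle\psi_i,f\rangle-\alpha\eta(G\hat s)_i&&(i\le k),\\
\hat s_i&=\frac{b_{n_i}}{\alpha\eta}\big(d_i\langle\psi_i,f\rangle-\alpha\eta(G\hat s)_i\big)&&(i>k).
\end{aligned}
\end{equation}
The logarithm enters this system only through the quantity
\[
\xi=\eps^{2N}L.
\]
Indeed, Lemma \ref{lem:In} gives
\begin{align*}
\frac{\alpha\eta}{b_n}&=\phi_n(R)^2\Big(c_n^2\xi+\eps^{2N-2n}\,\frac{\sigma+\eps^2r_n}{2n}\Big)&&(1\le n\le N),\\
\frac{\alpha\eta}{b_0}&=\phi_0(R)^2\Big(\xi+\eps^{2N}r_0+\frac{(1-\sigma)\eps^{2N-2}}{\lambda}\Big),\\
\frac{b_n}{\alpha\eta}&=\frac{2n\,\eps^{2n-2N}}{\phi_n(R)^2\big(\sigma+\eps^2r_n+2nc_n^2\eps^{2n-2N}\xi\big)}&&(n>N).
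\end{align*}
The second line occurs only in class $\mathsf e$, where $N\ge3$. The third line is $O(\eps^2)$ uniformly in $n$.

We now regard $\eps$ and $\xi$ as \emph{independent} complex variables near $0$. Then \eqref{eq:scaled} is a holomorphic equation for $(\nu,f,(\hat s_i)_{i\ne k})$, where $f$ lies in the given class and $\hat s\in\ell^2$. At $\eps=0$ we have $\lambda=\rho^2$ and $\hat s_i=0$ for $i>k$. With $t_i=d_i\hat s_i$, the remaining equations are
\begin{equation}\label{eq:limit}
\nu f=\psi_k+\sum_{i<k}t_i\psi_i,\qquad \langle\psi_i,f\rangle=\xi t_i\quad(i<k),\qquad \langle\psi_k,f\rangle=\xi+\beta,
\end{equation}
where $\beta=\sigma\,(N!)^2(2/\rho)^{2N}/(2N)$. At $\xi=0$ they have the solution
\[
\nu_0=\|\psi_k^\perp\|^2/\beta,\qquad f_0=\psi_k^\perp/\nu_0 .
\]

\begin{proposition}\label{prop:ift}
System \eqref{eq:scaled} has a solution that is holomorphic in $(\eps,\xi)$ near $(0,0)$, with $\nu(0,0)=\nu_0$ and $f(0,0)=f_0$. The function $U(\eps,\xi)=u_f-\alpha\eta\,\cG\gamma^*\hat s$ is holomorphic with values in $H^1_K$.

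Let $A=\sum_{i<k}\psi_i\psi_i^*$. For small $\xi\ne0$ and $z=\xi\,\nu(0,\xi)$,
\begin{equation}\label{eq:resolvent}
f(0,\xi)=\xi\,(z-A)^{-1}\psi_k,\qquad \langle\psi_k,(z-A)^{-1}\psi_k\rangle=1+\beta/\xi .
\end{equation}
\end{proposition}

\begin{proof}
Linearize \eqref{eq:scaled} in the unknowns at $(\eps,\xi)=(0,0)$. The equations with $i>k$ linearize to the identity. It remains to show that the following square finite system has only the trivial solution:
\[
\dot\nu f_0+\nu_0\dot f=\sum_{i<k}\dot t_i\psi_i,\qquad \langle\psi_i,\dot f\rangle=0\quad(i\le k).
\]
The vector $f_0$ lies in the span of $\psi_0,\dots,\psi_k$ and is orthogonal to $\psi_i$ for $i<k$. Taking the inner product with $f_0$ therefore gives $\dot\nu=0$. Then $\dot f$ lies in the span of $\psi_0,\dots,\psi_{k-1}$ and is orthogonal to it, so $\dot f=0$ and $\dot t_i=0$. The holomorphic implicit function theorem applies.

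To get \eqref{eq:resolvent}, multiply the first equation of \eqref{eq:limit} by $\xi$. This gives $(z-A)f=\xi\psi_k$. Since $z$ is small and nonzero, $z-A$ is invertible. The last equation of \eqref{eq:limit} gives the second identity.
\end{proof}

\subsection{Asymptotic expansion of the eigenvalues}

\begin{theorem}\label{thm:asym}
For small $\eps$, each of the classes $1,\mathsf e,\mathsf o$ has exactly $m$ eigenvalues $\lambda_0,\dots,\lambda_{m-1}$ near $\rho^2$, and they are simple within the class. If $n_k=N\ge1$, then
\begin{equation}\label{eq:asym}
\lambda_k=\rho^2+\sigma\,\frac{4\pi N}{|Y|}\,\frac{\|\psi_k^\perp\|^2}{(N!)^2}\Big(\frac{\rho\eps}2\Big)^{2N}(1+o(1)).
\end{equation}
The remaining eigenvalue $\lambda_0$ of class $\mathsf e$ satisfies
\begin{equation}\label{eq:mono}
\lambda_0-\rho^2\sim\frac{2\pi|S|}{|Y|\,|\ln\eps|}\quad(\sigma=1),\qquad \lambda_0-\rho^2\sim\frac{\pi|S|\rho^2\eps^2}{|Y|}\quad(\sigma=-1).
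\end{equation}
\end{theorem}

\begin{proof}
Put $\xi=\eps^{2N}L$ in Proposition \ref{prop:ift}. By Lemma \ref{lem:equiv}, $\rho^2+\alpha\eps^{2N}\nu(\eps,\eps^{2N}L)$ is an eigenvalue, and it satisfies \eqref{eq:asym}.

In class $\mathsf e$ we have $b_n=O(\eps^6)=o(b_0)$ for $n\ge3$. So on this class $\cM=\rho^2-\lambda+b_0(d_0^2\psi_0\psi_0^*+o(1))$. Its largest eigenvalue vanishes at $\lambda-\rho^2\sim\alpha|S|/I_0$, which is \eqref{eq:mono} by \eqref{eq:I0}.

Within a class these $m$ eigenvalues differ from $\rho^2$ by different orders, so they are distinct. By the count in Section 2.4 there are no others.
\end{proof}

\section{The conical singularity in every band}

The leading term $Q(\psi_k^\perp)$ of the flux might vanish for some shells. The next lemma allows us to use the dependence on $\xi$ instead.

\begin{lemma}\label{lem:log}
Let $\Phi$ be holomorphic near $(0,0)\in\bbC^2$ and not identically zero. Then $\Phi(\eps,\eps^{2N}L)\ne0$ for all sufficiently small $\eps>0$.
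\end{lemma}

\begin{proof}
Give the monomial $\eps^i\xi^j$ the weight $i+2Nj$, and let $w$ be the least weight in the Taylor series of $\Phi$. The terms of weight $w$ contribute $\eps^w\,\Pi(L)$, where $\Pi$ is a nonzero polynomial. The other terms contribute $O((\eps L)^{w+1})$, which is of smaller order.
\end{proof}

\begin{theorem}\label{thm:small}
For every $\lm$ there is $\eps_0>0$ such that the spectrum at $K$ is regular below $\lm$ for all $0<\eps<\eps_0$. A shell $S$ gives rise to exactly $|S|/3$ Dirac points and $|S|/3$ simple eigenvalues. The slope of the Dirac point $\lambda_k$ satisfies
\begin{equation}\label{eq:slope}
\lim_{\eps\to0}v_D=\frac{\big|\sum_{p\in S}\zeta_p\,\psi_k^\perp(p)^2\big|}{2\,\|\psi_k^\perp\|^2}.
\end{equation}
\end{theorem}

\begin{proof}
Only finitely many shells are involved, so it suffices to treat one.

We first show that the eigenvalues of Theorem \ref{thm:asym} are distinct. The orders $N$ in class $1$ are not divisible by $3$, and those in classes $\mathsf e,\mathsf o$ are. The shift \eqref{eq:mono} is of a different order from \eqref{eq:asym} if $\sigma=1$, and of the opposite sign if $\sigma=-1$. So the only possible coincidence is between eigenvalues of classes $\mathsf e$ and $\mathsf o$ with the same order $N=3h$.

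Let $\nu^{\mathsf e},\nu^{\mathsf o}$ be the corresponding functions of Proposition \ref{prop:ift}. Suppose that $\nu^{\mathsf e}(0,\xi)\equiv\nu^{\mathsf o}(0,\xi)$. The variable $z=\xi\nu(0,\xi)$ covers a neighborhood of $0$ because $\nu_0\ne0$, and $\beta$ is the same for both classes. By \eqref{eq:resolvent}, the two rational functions in Lemma \ref{lem:alg}(ii) would then agree near $0$, which is impossible. Lemma \ref{lem:log}, applied to $\nu^{\mathsf e}-\nu^{\mathsf o}$, shows that the two eigenvalues differ for small $\eps$.

Next let $\lambda_k$ be of class $1$, with eigenfunction $u$. By \eqref{eq:local}, the function $\Phi(\eps,\xi)=Q(U(\eps,\xi))$ is holomorphic, and $Q(u)=\Phi(\eps,\eps^{2N}L)$. By \eqref{eq:resolvent},
\[
\Phi(0,\xi)=\xi^2\,Q\big((z-A)^{-1}\psi_k\big),\qquad z=\xi\nu(0,\xi).
\]
This is not identically zero, by Lemma \ref{lem:alg}(i). Lemma \ref{lem:log} gives $Q(u)\ne0$ for small $\eps$.

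Finally, $Q(u)\to Q(f_0)$ and $\|u\|\to\|f_0\|$ by Lemma \ref{lem:equiv}. Formula \eqref{eq:slope} follows from Lemma \ref{lem:K} and \eqref{eq:Qf}.
\end{proof}

\begin{remark}\rm
For $\rho=K$ and $\rho=2K$, the limit \eqref{eq:slope} is $1/2$. For $\rho=\sqrt7K$ we have $|S|=6$ and $\sum\zeta_p^3=60\cdot7^{-3/2}$. There are two Dirac points, at distances of order $\eps^2$ and $\eps^4$ from $\rho^2$, and both have limiting slope $5\cdot7^{-3/2}$. The second is the one whose calculation is omitted in \cite[Section 5.2]{LLZ}. Our limiting slopes for $2K$ and $\sqrt7K$ are half of those printed in Section 5 of the arXiv version of \cite{LLZ}.
\end{remark}

\section{Dirac points for obstacles of arbitrary size}

\subsection{Analytic eigenvalue branches}

The first lemma is stated for noncircular obstacles, as needed in Section 7. The classes $0,\pm1$, the map $\cP$ and Lemma \ref{lem:K} use only the invariance under rotation by $\pi/3$.

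\begin{lemma}\label{lem:kato}
Let $\varrho_0,\varrho_1$ be smooth $\pi/3$-periodic functions with values in $(0,a/2)$. Consider the obstacles $\{r<(1-s)\varrho_0(\theta)+s\varrho_1(\theta)\}$ for $0\le s\le1$. In each of the classes $0$ and $1$, the eigenvalues at $K$ can be enumerated, with multiplicity, by real-analytic functions $\lambda_j(s)$ with $|\lambda_j'|\le C(1+\lambda_j)$. The orthonormal eigenfunctions can be chosen so that $Q(u_j(s))$ is real-analytic.
\end{lemma}

\begin{proof}
Choose a smooth map $r\mapsto T(r,\theta)$ with $\partial_rT>0$ from $[\varrho_0(\theta),a/2]$ onto $[\varrho_1(\theta),a/2]$, which is $\pi/3$-periodic in $\theta$ and equals $r$ near $a/2$. The maps $r\mapsto(1-s)r+sT(r,\theta)$ define diffeomorphisms between the perforated domains, and they commute with the symmetries. Pull back the eigenfunctions and multiply by the square root of the Jacobian. In each class this gives a self-adjoint holomorphic family of type (B) with compact resolvent.

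By the Rellich--Kato theorem \cite[Theorem VII.3.9 and Section VII.4]{Kato}, such a family has a complete orthonormal system of eigenfunctions that, together with their eigenvalues, are analytic on the whole interval. They are analytic in the form norm, so $Q(u_j(s))$ is analytic. The derivative of the form is bounded on $H^1$, which gives the estimate.
\end{proof}

For disks, the branches on overlapping intervals of radii fit together. We obtain real-analytic branches $\lambda_j(\eps)$ on all of $(0,a/2)$.

\subsection{Boundedness of the branches as the obstacles shrink}

\begin{lemma}\label{lem:ode}
Let $\ell\ge1$, $\lambda\ge0$ and $T:=\ell^2-\lambda\eps^2>0$. Let $y$ solve $r(ry')'=(\ell^2-\lambda r^2)y$ with $y(\eps)=1$ and $y'(\eps)=0$. For $\eps$ small, depending only on $a$,
\[
T\le C\eps^{1/4}W,\qquad W:=\int_\eps^{a/2}\Big(y'^2+\Big(\frac{\ell^2}{r^2}+\lambda\Big)y^2\Big)r\,dr,
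\]
where $C$ is independent of $\ell,\lambda,\eps$.
\end{lemma}

\begin{proof}
In the variable $t=\ln(r/\eps)$ the equation is $y_{tt}=qy$, where $q=\ell^2-\lambda r^2$. Let $r_1\le\infty$ be the first zero of $y'$ after $\eps$. Then $y$ increases on $[\eps,r_1]$.

\emph{Case $r_1\ge\eps^{1/2}$.} If $\lambda\eps^{3/2}\ge\ell^2/2$, then $W\ge\lambda\int_\eps^{\sqrt\eps}r\,dr\ge\ell^2\eps^{-1/2}/8$. Otherwise $q\ge1/2$ for $r\le\eps^{3/4}$, so $y\ge\cosh(t/\sqrt2)$ there. Then $W\ge\ell^2\int y^2dt\ge c\,\ell^2\eps^{-1/4}$. In both situations the claim follows from $T\le\ell^2$.

\emph{Case $r_1<\eps^{1/2}$.} Put $y_1=y(r_1)\ge1$ and $q_1=-q(r_1)$. The integral of $qy\,dt$ over $\eps\le r\le r_1$ vanishes, so $q_1>0$. The derivative $|q_t|=2\lambda r^2$ is at most $2\ell^2$ where $q>0$, and at least $2\ell^2$ where $q<0$. Integrating over $\eps\le r\le r_1$, we obtain
\[
\frac{T^2}{4\ell^2}\le\int_{q>0}qy\,dt=\int_{q<0}|q|y\,dt\le\frac{y_1q_1^2}{4\ell^2}.
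\]
Hence $T\le q_1y_1^2$. Now let $w=\sqrt r\,y$ and
\[
E(r)=w'^2+\Big(\lambda-\frac{\ell^2-1/4}{r^2}\Big)w^2 .
\]
The equation gives $E'=2(\ell^2-1/4)w^2/r^3\ge0$. Therefore
\[
T\eps^{-1/2}\le\frac{q_1y_1^2}{r_1}\le E(r_1)\le\frac4a\int_{a/4}^{a/2}E\,dr\le CW.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:bounded}
Every analytic branch $\lambda_j(\eps)$ stays bounded as $\eps\to0$.
\end{proposition}

\begin{proof}
Normalize the eigenfunction by $\int_{Y_\eps}|u|^2=1$. We use Hadamard's formulas \cite{Henry}, which hold along analytic branches. In the Dirichlet case $\lambda_j'=\int_{\partial D_\eps}|\partial_ru|^2\ge0$, and the claim follows.

In the Neumann case, write $u=\sum_\ell u_\ell(r)e^{i\ell\theta}$ for $\eps\le r<a/2$. Then
\[
\lambda_j'=\int_{\partial D_\eps}\big(\lambda_j|u|^2-\eps^{-2}|\partial_\theta u|^2\big)=\frac{2\pi}\eps\sum_\ell(\lambda_j\eps^2-\ell^2)|u_\ell(\eps)|^2 .
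\]
Apply Lemma \ref{lem:ode} to each negative term. This gives
\[
\lambda_j'\ge-C\eps^{-3/4}\int_{Y_\eps}(|\nabla u|^2+\lambda_j|u|^2)=-2C\eps^{-3/4}\lambda_j .
\]
Since $\eps^{-3/4}$ is integrable at $0$, the branch is bounded.
\end{proof}

\subsection{Classification of the eigenvalues at the vertex}

\begin{theorem}\label{thm:main}
Consider the Dirichlet or the Neumann problem. There is a countable set $\cE\subset(0,a/2)$ such that the following hold for every $\eps\in(0,a/2)\setminus\cE$.
\begin{itemize}
\item[(i)] Every eigenvalue at $K$ is either simple or an isotropic Dirac point.
\item[(ii)] The number of Dirac points at $K$ with frequency at most $\omega$ is $\dfrac{|Y_\eps|}{12\pi}\omega^2+o(\omega^2)$ as $\omega\to\infty$.
\end{itemize}
Moreover, for every $\lm$, the radii for which the spectrum is not regular below $\lm$ have no accumulation point in $[0,a/2)$.
\end{theorem}

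\begin{proof}
Let $\cE$ be the set of radii for which the spectrum at $K$ is not regular. Then (i) holds outside $\cE$ by Lemma \ref{lem:K}.

List together the analytic branches of classes $0$ and $1$. By Proposition \ref{prop:bounded}, any two of them stay below some $\lm$ as $\eps\to0$. By Theorem \ref{thm:small}, they take different values for small $\eps$. Since they are analytic, they meet only finitely often in each compact subinterval of $(0,a/2)$.

In the same way, a branch of class $1$ has $Q(u_j(\eps))\neq0$ for small $\eps$. Apply Lemma \ref{lem:kato} on an interval $[\eps_1,\eps_2]$ with $\eps_1$ small and $\eps_2<a/2$ arbitrary. It shows that $Q(u_j(\eps))$ has only finitely many zeros there. As there are countably many branches, $\cE$ is countable.

By the derivative bound in Lemma \ref{lem:kato}, only finitely many branches take a value below $\lm$ on a given compact subinterval. Together with Theorem \ref{thm:small}, this proves the last assertion.

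For $\eps\notin\cE$, the Dirac points at $K$ are in one-to-one correspondence with the eigenvalues of class $1$. A function of class $1$ is determined by its restriction to a sector of $Y_\eps$ of angle $2\pi/3$, subject to matching conditions on the sides. Its eigenvalues therefore lie between the Neumann and Dirichlet eigenvalues of this Lipschitz domain, whose area is $|Y_\eps|/3$. Weyl's law gives (ii).
\end{proof}

The total number of eigenvalues below $\omega^2$ is asymptotic to $|Y_\eps|\omega^2/(4\pi)$, and each Dirac point joins two bands. So two thirds of all bands, in the sense of density, have a Dirac point at $K$. The next result shows that the set $\cE$ cannot be omitted from the theorem.

\begin{proposition}\label{prop:exc}
For the Dirichlet problem, there is a radius at which some eigenvalue at $K$ is neither simple nor a Dirac point.
\end{proposition}

\begin{proof}
Let $\lambda_j^{\mathsf e}(\eps)$ and $\lambda_j^{\mathsf o}(\eps)$, $j\geq1$, be the ordered eigenvalues of the two classes. They are continuous in $\eps$. By Lemma \ref{lem:K}, it suffices to find a radius at which one of each class coincide.

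As $\eps\uparrow a/2$, monotonicity and compactness show that they converge to the eigenvalues of the Dirichlet form on $\{u\in H^1_K:u=0\text{ on }D_{a/2}\}$. Tile the plane by equilateral triangles with vertices in $\Lambda$. Functions in this space vanish on all edges of the tiling. Multiplication by $1$ on the upward triangles and by $-1$ on the downward ones therefore preserves the space and the form. It exchanges the classes $\mathsf e$ and $\mathsf o$. Hence the two classes have the same limiting eigenvalues, and for infinitely many $j$ we have $\lambda_{j+1}^{\mathsf e}>\lambda_j^{\mathsf o}$ near $\eps=a/2$.

As $\eps\to0$, the eigenvalues converge to the free ones. On each shell, the dimension of class $\mathsf e$ is at least that of class $\mathsf o$. It is strictly larger when $\rho/K$ is an integer prime to $3$, because the shell then contains a real point. Let $\lambda_j^{\mathsf o}(0)=\rho^2$ be large. There are at least $c\rho$ such shells below $\rho$, while the shell of radius $\rho$ has $o(\rho)$ points by the divisor bound. Thus $\lambda^{\mathsf e}_{j+1}(0)<\lambda_j^{\mathsf o}(0)$ for all large $j$. The intermediate value theorem completes the proof.
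\end{proof}

\section{Dirac points at other Bloch vectors}

We now show that any three degenerate plane waves produce a Dirac point, whether or not the Bloch vector has any symmetry.

\begin{theorem}\label{thm:three}
Suppose that the shell of radius $\rho$ at $\kappa_0$ consists of exactly three points $p_1,p_2,p_3$. In the Neumann case, suppose also that no two of them form the angle $\pi/3$. Put $\eta=\alpha/L$ if $\sigma=1$ and $\eta=\alpha\rho^2\eps^2/2$ if $\sigma=-1$. Then for every sufficiently small $\eps$ there is a Dirac point $(\kappa_\eps,\lambda_\eps)$ with
\[
|\kappa_\eps-\kappa_0|+|\lambda_\eps-\rho^2|=O(\eta).
\]
If $\kappa_0$ lies on the line $\Gamma M$, so does $\kappa_\eps$.
\end{theorem}

\begin{proof}
Put $\delta=\eta\hat\delta$ and $\lambda=\rho^2+\eta\nu$ in \eqref{eq:M}. By Lemma \ref{lem:In}, the leading part of $B$ is $b_0$ in the Dirichlet case. In the Neumann case it consists of $b_0$ and $b_1$, with $b_0J_0(\rho R)^2\sim\eta$ and $b_1J_1(\rho R)^2\sim-\eta$. Hence
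\begin{equation}\label{eq:M3}
\eta^{-1}\cM\longrightarrow\diag(2p_i\cdot\hat\delta-\nu)+\Theta,\qquad
\Theta_{ij}=\begin{cases}1,&\sigma=1,\\ 1-2\,\zeta_{p_i}\cdot\zeta_{p_j},&\sigma=-1.\end{cases}
\end{equation}
The convergence is uniform on bounded complex sets, and so it also holds for derivatives. By hypothesis, $\Theta_{ij}\ne0$ for $i\ne j$.

A real symmetric $3\times3$ matrix with nonzero off-diagonal entries has rank one exactly when
\begin{equation}\label{eq:rank}
\cM_{ii}=\cM_{ij}\cM_{ik}/\cM_{jk}\qquad\text{for }\{i,j,k\}=\{1,2,3\}.
\end{equation}
These are three real equations for $(\hat\delta,\nu)\in\bbR^3$. In the limit \eqref{eq:M3} they are affine. Their linear part $(\hat\delta,\nu)\mapsto(2p_i\cdot\hat\delta-\nu)_i$ is invertible, because three points on a circle are not collinear. So the limiting equations have a unique solution, and \eqref{eq:rank} has a unique solution close to it for small $\eps$. This gives an eigenvalue $\lambda_\eps$ of multiplicity exactly two at a point $\kappa_\eps$. If $\kappa_0$ lies on $\Gamma M$, then reflection in this line preserves the equations, and uniqueness puts $\kappa_\eps$ on the line.

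The limiting matrix is $\pm ww^T$, where $w\in\bbR^3$ has no zero entry. By \eqref{eq:system} and Lemma \ref{lem:equiv}, the eigenspace converges to $\{u_f:f\perp w\}$. By \eqref{eq:local} and \eqref{eq:freeflux}, for a unit vector $e$ the matrix of $e\cdot\bF$ converges to the compression of $\diag(2p_i\cdot e)$ to $w^\perp$.

Suppose this compression were $c$ times the identity. Then $\diag(2p_i\cdot e-c)=wy^T+yw^T$ for some $y\in\bbR^3$. The off-diagonal entries give $y_i/w_i=-y_j/w_j$ for all $i\ne j$, so $y=0$. The points $p_i$ would then be collinear, a contradiction. By compactness of the unit circle, the criterion of Lemma \ref{lem:cone} holds for small $\eps$.
\end{proof}

\begin{corollary}\label{cor:dense}
Let $O$ be a nonempty open subset of the Brillouin zone, or of the segment $\Gamma M$. For all sufficiently small $\eps$, both the Dirichlet and the Neumann problem have a Dirac point with Bloch vector in $O$.
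\end{corollary}

\begin{proof}
We use Dirichlet's theorem for $\bbZ[\tau]$: every invertible residue class modulo $q$ contains infinitely many split prime elements \cite[Theorem VII.13.2]{Neukirch}. Let $q\equiv2\bmod3$ be a large prime.

First let $O$ be open in the plane. It contains at least a constant times $q^2$ points $2Mc/q$ with $c\in\bbZ[\tau]$. At most $6q$ classes $c$ modulo $q$ satisfy $\bar c\equiv uc$ for some unit $u$. Choose $c$ outside these classes with $\kappa_0=2Mc/q\in O$. Choose split primes $\varpi_1\equiv c$ and $\varpi\equiv1$ modulo $q$ with different norms.

Every $z\in\bbZ[\tau]$ with $|z|=|\varpi_1\varpi^2|$ has the form $u\varpi_1\varpi^i\bar\varpi^{2-i}$ or $u\bar\varpi_1\varpi^i\bar\varpi^{2-i}$, with $u$ a unit and $i\in\{0,1,2\}$. It is congruent to $uc$ or $u\bar c$, respectively. Exactly three of these numbers are congruent to $c$, namely $\varpi_1\varpi^i\bar\varpi^{2-i}$. The corresponding points $2Mz/q$ form a shell at $\kappa_0$. Their ratios are nonzero powers of $\varpi/\bar\varpi$, which is not a root of unity, so the angle $\pi/3$ does not occur. Theorem \ref{thm:three} applies.

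For the segment $\Gamma M$, take $c\in\bbZ$ with $0<c<q/2$ and $2Mc/q\in O$. Repeat the argument with a rational prime $\varpi_1\equiv c\bmod q$ such that $\varpi_1\equiv2\bmod3$.
\end{proof}

\begin{remark}\rm
At $\kappa_0=\frac45M$, the points $\kappa_0+2Mz$ with $z=1$ and $z=(-3\pm\sqrt{-3})/2$ form a shell with six free eigenvalues below it. At $\kappa_0=\frac12M$, the points with $z=-2$ and $z=\pm\sqrt{-3}$ form a shell with nine below it. In the Dirichlet case the limiting solution of \eqref{eq:rank} is $\hat\delta=0$, $\nu=0$, and the third eigenvalue lies above the double one, at $\nu=3+o(1)$. So for small $\eps$ the segment $\Gamma M$ carries Dirac points joining bands $7$ and $8$, and bands $10$ and $11$. These are the two pairs of bands for which crossings were observed numerically in \cite[Section 5]{LLZ}.
\end{remark}

\section{Dirac points for other honeycomb structures}

\subsection{Noncircular obstacles}

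\begin{theorem}\label{thm:shape}
Consider the Dirichlet or the Neumann problem with the obstacle $\{r<\varrho(\theta)\}$, where $\varrho$ is smooth and $\pi/3$-periodic with values in $(0,a/2)$. For $\varrho$ in a residual set in the $C^\infty$ topology, every eigenvalue at $K$ is simple or an isotropic Dirac point.
\end{theorem}

\begin{proof}
Fix $\eps\notin\cE$ and any $\varrho$. Apply Lemma \ref{lem:kato} with $\varrho_0=\eps$ and $\varrho_1=\varrho$. At $s=0$ the branches are pairwise distinct, and $Q\ne0$ on those of class $1$. By analyticity, the spectrum is regular for all but countably many $s\in[0,1]$. Hence the regular shapes are dense. For each $n$, regularity of the first $n$ eigenvalues in each class is an open condition. The regular shapes thus form a dense $G_\delta$ set.
\end{proof}

\subsection{Schr\"odinger operators}

Let $\mathcal V$ be the Fr\'echet space of smooth real $\Lambda$-periodic potentials that are invariant under rotation by $\pi/3$. These are the honeycomb lattice potentials of \cite{FW}. Lemmas \ref{lem:cone} and \ref{lem:K} hold for $-\Delta+V$ with the same proofs, with the cone described by \eqref{eq:cone}.

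For a shell $S$ at $K$, let $V_S=[\hat V(p-q)]_{p,q\in S}$ be the matrix of Fourier coefficients. We call it \emph{regular} if its eigenvalues in classes $0$ and $1$ are pairwise distinct and $Q\ne0$ on its eigenvectors of class $1$. For the first shell this is the condition $V_{1,1}\neq0$ of \cite{FW}.

\begin{theorem}\label{thm:pot}
The potentials $V\in\mathcal V$ for which $V_S$ is regular for every shell form a residual set. For each such $V$ and all but countably many $g\in\bbR$, every eigenvalue of $-\Delta+gV$ at $K$ is simple or an isotropic Dirac point. In particular, there are infinitely many Dirac points.
\end{theorem}

\begin{proof}
Fix $S$ and let $\Psi_n=\big[\sum_{|\ell|=n}\zeta_p^\ell\zeta_q^{-\ell}\big]_{p,q\in S}$. On each of the classes $1,\mathsf e,\mathsf o$, this matrix acts as $\psi_k\psi_k^*$ if $n=n_k$ for some $k$, and as zero otherwise.

We first construct a regular finite sum $\sum t_n\Psi_n$, by choosing $t_0=1$ and then $t_1,t_2,\ldots>0$ in turn. Suppose that the nonzero eigenvalues of $A=\sum_{i<n}t_i\Psi_i$ satisfy the regularity conditions. They continue to do so when we add $t\Psi_n$ with $t$ small. In a class with $n=n_k$ and $k<m$, the rank increases by one and a small eigenvalue $z>0$ appears. It satisfies $t\langle\psi_k,(z-A)^{-1}\psi_k\rangle=1$ and has the eigenvector $(z-A)^{-1}\psi_k$. By Lemma \ref{lem:alg}, for small $t$ we have $Q\neq0$ on this vector in class $1$, and the new eigenvalues of classes $\mathsf e$ and $\mathsf o$ differ. After finitely many steps no kernel remains, and the sum is regular.

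This sum equals $V^*_S$ for some $V^*\in\mathcal V$. Indeed, periodizing a radial function $V_0\in C_c^\infty(0,a/2)$ gives the matrix
\[
\alpha\sum_n\Psi_n\int V_0(r)J_n(\rho r)^2\,r\,dr .
\]
If a real linear functional $\mathcal L$ annihilates all these matrices, then $\sum_n\mathcal L(\Psi_n)J_n(\rho r)^2=0$ on $(0,a/2)$. Looking at the lowest power of $r$ shows that $\mathcal L(\Psi_n)=0$ for all $n$. So the linear space of these matrices contains every finite real combination of the $\Psi_n$.

For any $V\in\mathcal V$, the analytic Hermitian family $(1-s)V_S+sV_S^*$ is regular at $s=1$, and hence for all $s$ outside a discrete set. Regularity of $V_S$ is therefore a dense condition on $V$, and it is clearly open. Baire's theorem gives the first assertion.

Finally, the eigenvalues of $-\Delta+gV$ in each class are given by analytic branches on the whole line $g\in\bbR$. At $g=0$ each branch starts from a shell $S$. Its derivative there is an eigenvalue of $V_S$, and its eigenfunction is $u_f$ for a corresponding eigenvector $f$. If every $V_S$ is regular, then no two branches of classes $0$ and $1$ coincide identically, and $Q$ does not vanish identically on any branch of class $1$. Analyticity gives the second assertion.
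\end{proof}

\end{document}
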